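\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\vol}{\mathfrak v}

\title{The sharp rate of convergence of singular K\"ahler--Einstein metrics to tangent cones with smooth link}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A singular K\"ahler--Einstein metric whose tangent cone has a smooth link is known to approach the cone at some logarithmic rate, and at a polynomial rate precisely when the two cones of Donaldson--Sun agree. We show that when they differ, the rate is exactly $|\log r|^{-1/2}$, and that a finite-dimensional Kempf--Ness flow describes the metric up to bounded distortion. We also find the growth of holomorphic functions up to constants, and construct Ricci-flat metrics which realize the rate.
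\end{abstract}

\section{Introduction}
\subsection{The theory}

A non-collapsed limit of polarized K\"ahler--Einstein manifolds has a unique tangent cone $\cC$ at each point. Donaldson--Sun \cite{DS} showed that the singularity degenerates to $\cC$ in two algebraic steps, through an intermediate cone $W$. Suppose the link of $\cC$ is smooth. How fast does the metric converge to $\cC$?

Colding--Minicozzi \cite{CM} proved a rate $|\log r|^{-\beta}$ for general Einstein limits. Their $\beta>0$ comes from a \L ojasiewicz inequality and is not explicit. A rate $r^{c}$ was proved by Hein--Sun \cite{HS} and Chiu--Sz\'ekelyhidi \cite{CS} for singularities isomorphic to their cones. Zhang \cite{Zhang} proved that such a rate holds if and only if $W\cong\cC$. To our knowledge the true rate for $W\not\cong\cC$ has remained open. We show that it is the same for all such singularities, in every dimension.

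The difficulty is that the relevant weight is an indicial root of the linearised Monge--Amp\`ere operator. We use the idea of Wang \cite{Wang} for such weights: separate the component in the kernel on the link, measure it through its derivative in $t=-\log r$, and use weights polynomial in $t$. Here the kernel component is a path in a reductive group, and it runs off to infinity.

\begin{Def}\label{Def cone}
Let $(\cC,g_\cC,J_\cC,\omega_\cC)$ be a Ricci-flat K\"ahler cone of complex dimension $n\geq3$, with $X=\cC\setminus\{0\}$ smooth. It is a normal affine variety with a log terminal singularity. Let $R_d$ be its space of holomorphic functions homogeneous of degree $d$. Embed $\cC$ in $\C^N$ by a homogeneous basis $z_1,\dots,z_N$ of $\bigoplus_{0<d\leq d_0}R_d$, with $d_0$ large. Give $z_a$ its degree $d_a$, put $\Lambda=\operatorname{diag}(e^{d_a})$, and let $\widehat G$ be the centralizer of $\Lambda$ in $GL_N(\C)$.

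Let $W\subset\C^N$ be an $n$-dimensional variety with homogeneous ideal, and $b_j\in\widehat G$. We say that $W$ \emph{degenerates to $\cC$ along} $(b_j)$ if $b_{j+1}b_j^{-1}\to1$ and, in each degree, the ideal of $b_jW$ converges to that of $\cC$ in the Grassmannian. We write $W\cong\cC$ if $W\in\widehat G\cdot\cC$. This is the same as an isomorphism of graded coordinate rings.
\end{Def}

\begin{Def}\label{Def germ}
A \emph{K\"ahler--Einstein germ with tangent cone $\cC$} is a germ of a variety $(Z,0)\subset\C^N$, with a K\"ahler--Einstein metric $(g,J,\omega)$ on $Z\setminus\{0\}$, such that the following holds for some $b_j\in\widehat G$.
\begin{itemize}
\item[(a)] The lowest degree terms of the germs vanishing on $Z$ generate the ideal of a variety $W$, and $W$ degenerates to $\cC$ along $(b_j)$.
\item[(b)] The submanifolds $b_j\Lambda^jZ$, with the metrics $e^{2j}\omega$, converge smoothly to $(X,\omega_\cC)$ on compact subsets of $\C^N\setminus\{0\}$.
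\end{itemize}
\end{Def}

\begin{rmk}
By \cite[Section 3]{DS}, a point of a non-collapsed limit of polarized K\"ahler--Einstein manifolds defines such a germ whenever its tangent cone has a smooth link. The convergence there is stated up to unitary elements of $\widehat G$, which we absorb into $b_j$. It is smooth away from the vertex by the regularity theory for Einstein metrics. We use nothing else about the origin of the metric. For $n\leq2$ one only gets orbifold points.
\end{rmk}

Our main result is the following.

\begin{thm}\label{Thm rate}
Let $Z$ be a K\"ahler--Einstein germ with tangent cone $\cC$. There is a diffeomorphism $\Phi$ from a punctured neighbourhood of $0$ in $\cC$ to one in $Z$, and a number $c>0$, such that for every $k\geq0$
\[
r^k|\nabla^k(\Phi^*g-g_\cC)|+r^k|\nabla^k(\Phi^*J-J_\cC)|\leq
\begin{cases}C_k\,r^c&\text{if }W\cong\cC,\\ C_k\,|\log r|^{-1/2}&\text{if }W\not\cong\cC.\end{cases}
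\]
If $W\not\cong\cC$, no diffeomorphism $\Phi'$ between such neighbourhoods satisfies
\begin{equation}\label{equ too fast}
|\Phi'^*g-g_\cC|+r|\nabla(\Phi'^*g-g_\cC)|=o(|\log r|^{-1/2}).
\end{equation}
\end{thm}

The case $W\cong\cC$ is Zhang's, and comes out of the same proof.

Let $G$ be the identity component of the stabilizer of $\cC$ in $\widehat G$. It is the complexification of a compact group $K$. In Section \ref{section models} we define a Hermitian representation $T$ of $G$, consisting of first-order deformations of $\cC$, and its quadratic moment map $y\mapsto A_{m(y)}\in i\operatorname{Lie}K$.

\begin{thm}\label{Thm flow}
Suppose $W\not\cong\cC$. After a change of coordinates in $\widehat G$, the cone $W$ determines a vector $y_*\in T\setminus\{0\}$ with $0\in\overline{Gy_*}$. Let $a(t)\in G$ solve the Kempf--Ness flow
\begin{equation}\label{equ KN}
\dot a=-A_{m(ay_*)}\,a,\qquad a(0)=1 .
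\end{equation}
Then $b_j\,a(j)^{-1}$ stays in a compact subset of $\widehat G$.
\end{thm}

\begin{rmk}
The reduction of canonical K\"ahler metrics to a finite-dimensional moment map is familiar from Sz\'ekelyhidi \cite{Sze} and Chen--Sun \cite{ChenSun}, and a slice in the Hilbert scheme is used in \cite{DS}. Identity (\ref{equ moment identity}) below is a conical form of Donaldson's moment map for the Ding functional \cite{DonDing}. We learned the comparison with an exact flow, through summable errors, from Haiden--Katzarkov--Kontsevich--Pandit \cite{HKKP}. Lam \cite{Lam} has recently proved parabolic results of this kind, and has described moment map flows by iterated filtrations. We do not use those results.
\end{rmk}

\begin{rmk}
At infinity the second case of Theorem \ref{Thm rate} cannot occur, by Sun--Zhang \cite{SZ}. We do not treat cones with singular link.
\end{rmk}

\subsection{Simple applications}

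Donaldson--Sun determine the size of a holomorphic function on the ball $B_r$ about the singular point up to factors $r^{\pm\epsilon}$. We determine it up to constants. Every non-zero holomorphic germ $f$ on $Z$ can be written as a homogeneous polynomial $P$ which does not vanish on $W$, plus terms of higher degree.

\begin{cor}\label{Cor growth}
In the setting of Theorem \ref{Thm flow}, let $d=\deg P$ and
\[
N_P(t)=\sup\{|P(z)|:\ z\in W,\ \|a(t)z\|\leq1\}.
\]
Then $\sup_{B_r}|f|\asymp r^d\,N_P(|\log r|)$, and $t^{-C}\leq N_P(t)\leq t^{C}$ for large $t$.
\end{cor}

\begin{rmk}
Suppose $A=A_{m(y_*)}$ satisfies $Ay_*=\kappa y_*$. Then $\kappa>0$ and $a(t)=(1+2\kappa t)^{-A/2\kappa}$. If $P\circ e^{sA}=e^{ws}P$ and $P$ does not vanish on $\cC$, we get $\sup_{B_r}|f|\asymp r^d|\log r|^{w/2\kappa}$.
\end{rmk}

Every degeneration allowed by Definition \ref{Def cone} comes from a metric.

\begin{thm}\label{Thm existence}
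If $W$ degenerates to $\cC$, then a punctured neighbourhood of the vertex of $W$ carries a Ricci-flat K\"ahler metric which makes it a K\"ahler--Einstein germ with tangent cone $\cC$.
\end{thm}

\begin{rmk}
The Mukai--Umemura threefold is K\"ahler--Einstein \cite{DonMU}, and Tian \cite{Tian} found other smooth Fano threefolds which degenerate to it under a one-parameter subgroup $\lambda$. Their anticanonical cones satisfy Definition \ref{Def cone} with $b_j=\lambda(1/j)$ and $W\not\cong\cC$. So the rate $|\log r|^{-1/2}$ is attained in complex dimension $4$.
\end{rmk}

\textbf{Organization of this note:} Section \ref{section preparation} collects facts on the cone and sets up a slice. The local models are built in Section \ref{section models}. Section \ref{section regularity} contains the estimate at the indicial weight, and the proofs of Theorems \ref{Thm rate} and \ref{Thm flow}. Corollary \ref{Cor growth} and Theorem \ref{Thm existence} are proved in Section \ref{section applications}. The Appendix contains two linear lemmas and the proof that (\ref{equ too fast}) is impossible.

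\section{Preparation}\label{section preparation}

Let $L=\{r=1\}\subset X$, $t=-\log r$, $S_j=\{j\leq t\leq j+1\}$ and $\psi=r^2/2$, so that $\omega_\cC=\ddb\psi$. Write $r\partial_r=E+\bar E$ with $E$ holomorphic, and let $\xi=J_\cC\,r\partial_r$. A tensor is \emph{invariant} if the flows of $r\partial_r$ and $\xi$ preserve it. Invariant functions are called \emph{basic}. Integrals over $L$ use the volume measure normalized to have mass one.

Let $\Box=\frac12\Delta$, the trace of $\ddb$. Then
\begin{equation}\label{equ box}
4\,\Box(\psi U)=U_{tt}-(2n+2)U_t+(\Delta_L+4n)U .
\end{equation}
Let $\cH$ be the space of real basic functions with $(\Delta_L+4n)v=0$, and put $\widehat\cH=\cH\oplus\R$, with the $L^2(L)$ norm $|v|$. By (\ref{equ box}),
\begin{equation}\label{equ log}
\Box(\psi v)=0,\qquad \Box(2\psi v\log r)=(n+1)v\qquad\text{for }v\in\cH .
\end{equation}

We use the following known facts.
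\begin{itemize}
\item[\textbf{F1.}] (Hein--Sun \cite[Theorem 2.14]{HS}.) A real harmonic function homogeneous of degree $2$ is the sum of a pluriharmonic function and some $\psi v$ with $v\in\cH$. The invariant holomorphic vector fields are exactly the sums $\nabla(\psi v)+J_\cC\nabla(\psi v')$ with $v,v'\in\widehat\cH$, and $J_\cC\nabla(\psi v')$ is Killing.
\item[\textbf{F2.}] $H^1(X,\cO_X)=0$, because $\cC$ is Stein and Cohen--Macaulay and $n\geq3$. Also $b_1(L)=0$, because $L$ has positive Ricci curvature.
\item[\textbf{F3.}] Let $J'$ be an invariant complex structure near $J_\cC$ with $J'r\partial_r=\xi$. It makes $L$ a Sasakian manifold with $b_1=0$. By basic Hodge theory \cite{ElK}, an invariant $\db_{J'}$-closed $(0,1)$-form $\beta$ with $\beta(\bar E)=0$ equals $\db_{J'}\sigma$ for a unique basic $\sigma$ of mean zero. The Schauder estimates for $\sigma$ in terms of $\beta$ hold for $J_\cC$, hence uniformly for $J'$ near $J_\cC$.
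\end{itemize}

By the choice of embedding, $\nabla(\psi v)$ is the restriction of a unique linear vector field $A_v\in\operatorname{Lie}\widehat G$. We have $A_1=\log\Lambda$ and $A_v\psi=2\psi v$ on $X$. By \textbf{F1}, the $iA_v$ form the Lie algebra of a compact connected group $K$ of isometries, and $G=K\exp\{A_v:v\in\widehat\cH\}$ is its complexification.

Let $\Omega$ be a parallel $(n,0)$-form on $X$, and fix $c_n$ with $c_n\Omega\wedge\bar\Omega=\omega_\cC^n$. The form $\Omega$ may be defined only up to a constant of modulus one, which affects none of our formulas. We have $\cL_E\Omega=n\Omega$ and $\cL_{\bar E}\Omega=0$.

\medskip
\textbf{The slice.} Suppose $W$ degenerates to $\cC$. Choose $D$ so that both ideals are generated in degrees $\leq D$. Let $\mathcal P$ be the polynomials of degree $\leq D$, and $I\subset\mathcal P$ those vanishing on $\cC$. Choose a graded $G$-invariant complement $I^\perp$. The graded subspaces near $I$ are the graphs
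\[
I_x=\{P+x(P):P\in I\},\qquad x:I\to I^\perp\ \text{linear and degree preserving}.
\]
The group $G$ acts linearly on such maps $x$, and the flows of $r\partial_r$ and $\xi$ act trivially. Let $V$ be a $G$-invariant complement to the tangent space of the orbit $\widehat G\cdot I$, with a $K$-invariant Hermitian norm. Let $\mathfrak m$ be a complement to $\operatorname{Lie}G$ in $\operatorname{Lie}\widehat G$. Then
\begin{equation}\label{equ slice}
\mathfrak m\times V\ni(B,x)\longmapsto e^BI_x
\end{equation}
is a chart near $I$ for the Grassmannian of graded subspaces. Write $W_x$ for the zero set of $I_x$.

Multiplying $b_j$ by elements tending to $1$, we can assume that $b_j$ takes the ideal of $W$, in degrees $\leq D$, to $I_{x_j}$, where $x_j\in V$ and $x_j\to0$. For large $j$ write $b_{j+1}b_j^{-1}=e^Ba$, with $B\in\mathfrak m$ small and $a\in G$ near $1$. Then $I_{x_{j+1}}=e^BI_{ax_j}$, so $B=0$ by (\ref{equ slice}). After one change of coordinates in $\widehat G$, and discarding finitely many $j$, we therefore have
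\begin{equation}\label{equ orbit}
W=W_{x_*},\qquad b_j\in G,\qquad x_j=b_jx_*\to0 .
\end{equation}
The orbit $\widehat G\cdot I$ is locally closed, so near $I$ it is the image of $\mathfrak m\times\{0\}$. Thus $W\cong\cC$ if and only if $x_*=0$. Let $\cO_*$ be the set of sufficiently small elements of $Gx_*\cup\{0\}$.

\medskip
\textbf{Dependence of the constants:} a bound $O(\cdot)$ holds in every $C^k$ norm on every compact subset of $X$. The constant may depend on $k$, the subset and the fixed data, but not on $j$ or $x$.

\section{The local models}\label{section models}

\subsection{Nearby cones as graphs}

Choose a complex complement $\nu$ to $TX$ in $T\C^N|_X$, preserved by $K$ and by dilations. Define $e_x:\C^N\to I^*$ by $e_x(z)(P)=(P+x(P))(z)$. Along $X$, the differential $de_0$ maps $\nu$ isomorphically onto a subbundle $\mathcal N\subset X\times I^*$. Choose an equivariant complex-linear projection $p$ onto $\mathcal N$.

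For small $x\in V$, the implicit function theorem gives a unique small section $\zeta_x$ of $\nu$ with
\begin{equation}\label{equ graph}
p_q\,e_x(q+\zeta_x(q))=0\qquad\text{for all }q\in X .
\end{equation}
It is invariant, and it is smooth and $K$-equivariant in $x$. We have $\zeta_x=\dot\zeta(x)+O(|x|^2)$, where $\dot\zeta$ is complex-linear. Put
\[
T=\{x\in V:\ e_x|_X\text{ is a section of }\mathcal N\}.
\]
This is a $G$-invariant subspace. Let $x\mapsto x^\top$ be the orthogonal projection onto $T$, which is $G$-equivariant. We put $y_*=x_*^\top$.

\begin{lem}\label{lem graph}
For $x\in\cO_*$, the set $W_x\setminus\{0\}$ is the graph of $\zeta_x$, and $|x-x^\top|\leq C|x|^2$.
\end{lem}
\begin{proof}
For small $x$, the set $W_x\setminus\{0\}$ lies in a thin conical neighbourhood of $X$, hence in the graph. It is a non-zero $2n$-dimensional cycle, and the graph is a connected $2n$-manifold. So the two agree by the constancy theorem. Expanding $e_x(q+\zeta_x)=0$ gives $(1-p)e_x|_X=O(|x|^2)$. The linear map $x\mapsto(1-p)e_x|_X$ has kernel $T$, which proves the estimate.
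\end{proof}

We next choose a good tangential gauge. In local coordinates on $X$ with $\Omega=dz^1\wedge\dots\wedge dz^n$, write $\dv Y=\partial_\mu Y^\mu$ and $\dv\varphi=\partial_\mu\varphi^\mu_{\bar\gamma}\,d\bar z^\gamma$.

\begin{lem}\label{lem harmonic}
For $y\in T$ there is an invariant section $w(y)$ of $T\C^N|_X$, complex-linear and $K$-equivariant in $y$, such that $w(y)-\dot\zeta(y)$ is tangent to $X$ and the following holds. The form $\varphi=\varphi(y)=\db w(y)$ takes values in $T^{1,0}X$, and
\begin{equation}\label{equ harmonic}
\varphi(\bar E)=0,\qquad\varphi\lrcorner\,\partial\psi=0,\qquad\dv\varphi=0 .
\end{equation}
Moreover $\varphi(y)\neq0$ if $y\neq0$.
\end{lem}
\begin{proof}
We have $dP(\dot\zeta(y))=-y(P)$ on $X$ for all $P\in I$. Applying $\db$ shows that $\varphi_0=\db\dot\zeta(y)$ is tangent to $X$. Invariance gives $\varphi_0(\bar E)=0$.

For a $(1,0)$-field $Y$ put $Y^\flat=Y^\mu\psi_{\mu\bar\gamma}d\bar z^\gamma$. Since $\bar E\psi=\psi$,
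\begin{equation}\label{equ flat}
Y\psi=Y^\flat(\bar E),\qquad(\db Y)\lrcorner\,\partial\psi=\db(Y\psi)-Y^\flat .
\end{equation}
Take $Y^\flat=\varphi_0\lrcorner\,\partial\psi$. Then $Y\psi=0$, and $\varphi_1=\varphi_0+\db Y$ satisfies the first two equations in (\ref{equ harmonic}). For basic $u$ define $Y_u$ by $Y_u^\flat=\db(\psi u)$. Then $Y_u\psi=\psi u$ and $\dv Y_u=\Box(\psi u)$. By (\ref{equ flat}), adding $\db Y_u$ preserves those two equations.

By \textbf{F3}, $\dv\varphi_1=\db\sigma$ with $\sigma$ basic. Let $v\in\cH$. The field $Y_v$ is holomorphic and divergence free. Integrating by parts in two ways gives
\[
\int_Xe^{-\psi}\sigma\,\psi v\;\omega_\cC^n=\int_Xe^{-\psi}\,\bar Y_v\sigma\;\omega_\cC^n=\int_Xe^{-\psi}(\varphi_1\lrcorner\,\partial\psi)(\bar Y_v)\;\omega_\cC^n=0 .
\]
So $\sigma\perp\cH$, and there is a unique basic $u\perp\cH$ with $\Box(\psi u)=-\sigma$. Put $w=\dot\zeta+Y+Y_u$.

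If $\varphi(y)=0$, the $a$-th component of $w(y)$ is holomorphic of degree $d_a$. By normality and the choice of embedding, it is a linear function. So $w(y)$ comes from $\operatorname{Lie}\widehat G$, and $y$ is tangent to $\widehat G\cdot I$. Since $y\in V$, we get $y=0$.
\end{proof}

Applying $\db$ to $\varphi\lrcorner\,\partial\psi=0$ shows that $\varphi_{\bar\beta\bar\gamma}=\varphi^\mu_{\bar\beta}\psi_{\mu\bar\gamma}$ is symmetric. By (\ref{equ harmonic}), the form $\varphi\lrcorner\,\Omega$ is closed, and the symmetric tensor $h(y)=4\operatorname{Re}(\varphi_{\bar\beta\bar\gamma}d\bar z^\beta d\bar z^\gamma)$ satisfies
\begin{equation}\label{equ TT}
\dv h(y)=0,\qquad h(y)(\partial_r,\cdot)=0 .
\end{equation}
From now on $T$ carries the $K$-invariant Hermitian product $\langle y,y'\rangle=\int_L\langle\varphi(y),\varphi(y')\rangle$, with the pointwise product computed in unitary frames. The $A_v$ are self-adjoint on $T$. Define the moment map $m:T\to\cH$ by
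\begin{equation}\label{equ m}
n(n+1)\int_Lm(y)\,v=\langle A_vy,y\rangle\qquad(v\in\cH),
\end{equation}
and write $m(x)=m(x^\top)$ for $x\in V$.

\subsection{The Ricci potential}

Let $f_x$ be the time-one flow on $X$ of the real vector field corresponding to $(w-\dot\zeta)(x^\top)$. Put $\phi_x=(\mathrm{id}+\zeta_x)\circ f_x$. For $x\in\cO_*$ this is a diffeomorphism $X\to W_x\setminus\{0\}$, and $\phi_x=\mathrm{id}+w(x^\top)+O(|x|^2)$ by Lemma \ref{lem graph}.

Let $J_x$ be the pulled back complex structure. Its $(1,0)$-forms are $\theta+\varphi_x\lrcorner\,\theta$, where $\theta$ is of type $(1,0)$ for $J_\cC$ and $\varphi_x=\varphi(x^\top)+O(|x|^2)$. We keep the same function $\psi$ as a K\"ahler potential, and put
\[
\lambda_x=\operatorname{Im}\partial_{J_x}\psi,\qquad\omega_x=d\lambda_x,\qquad g_x=\omega_x(\cdot,J_x\cdot).
\]
By the second equation in (\ref{equ harmonic}),
\begin{equation}\label{equ first order}
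\lambda_x=\lambda_0+O(|x|^2),\qquad g_x=g_\cC+h(x^\top)+O(|x|^2).
\end{equation}

The form $\Omega'=e^{\varphi_x\lrcorner}\Omega$ has type $(n,0)$ for $J_x$. So $d\Omega'=\beta\wedge\Omega'$ for an invariant $\db_{J_x}$-closed $(0,1)$-form $\beta$. We have $\beta(\bar E)=0$ because $\cL_{\bar E}\Omega'=0$, and $\beta=O(|x|^2)$ because $\varphi(x^\top)\lrcorner\,\Omega$ is closed. Write $\beta=\db_{J_x}\sigma$ by \textbf{F3}. Then $\Omega_x=e^{-\sigma}\Omega'$ is closed, and
\begin{equation}\label{equ Omega}
\Omega_x=\Omega+\varphi(x^\top)\lrcorner\,\Omega+O(|x|^2).
\end{equation}
Define
\[
\vol_x=c_n\Omega_x\wedge\bar\Omega_x=e^{\rho_x}\omega_x^n .
\]
The function $\rho_x$ is basic and $O(|x|^2)$. By the estimate in \textbf{F3}, applied to the difference of two solutions, $\rho_x-\rho_{x'}=O(|x-x'|)$ for $x,x'\in\cO_*$.

\begin{prop}\label{prop moment}
For $x\in\cO_*$, the orthogonal projection of $\rho_x$ to $\cH$ is $(n+1)\,m(x)+O(|x|^3)$.
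\end{prop}
\begin{proof}
Let $v\in\cH$, $y=x^\top$ and $Y=J_\cC\nabla(\psi v)$. Then $Y\psi=0$, $\cL_Y\Omega=0$ and $\lambda_0(Y)=\psi v$. For $n$-forms put
\[
(\alpha,\alpha')=c_n\int_Xe^{-\psi}\alpha\wedge\bar\alpha' .
\]
The flow of $Y$ preserves this pairing. Since $\Omega_x$ is closed and of type $(n,0)$ for $J_x$, Stokes' theorem gives
\begin{equation}\label{equ moment identity}
(\cL_Y\Omega_x,\Omega_x)=c_n\int_Xe^{-\psi}\,\partial_{J_x}\psi\wedge\iota_Y\Omega_x\wedge\bar\Omega_x=i\int_Xe^{-\psi}\lambda_x(Y)\,e^{\rho_x}\omega_x^n .
\end{equation}

\emph{The left side.} Since $\cL_Y\Omega=0$, it equals $(\cL_Y\alpha,\alpha)$ with $\alpha=\Omega_x-\Omega$. By equivariance and complex linearity, $\cL_Y(\varphi(y)\lrcorner\,\Omega)=-i\,\varphi(A_vy)\lrcorner\,\Omega$. For symmetric $\varphi,\varphi'$ one has
\[
c_n(\varphi\lrcorner\,\Omega)\wedge\overline{\varphi'\lrcorner\,\Omega}=-\langle\varphi,\varphi'\rangle\,\omega_\cC^n .
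\]
Put $\mathsf M=\int_Xe^{-\psi}\omega_\cC^n$. By (\ref{equ Omega}), the left side is $i\mathsf M\langle A_vy,y\rangle+O(|x|^3)$.

\emph{The right side.} Let $\epsilon=\lambda_x-\lambda_0$, and define $\Xi$ by $\iota_\Xi\omega_\cC=\epsilon$. Then $\Xi\psi=\epsilon(\xi)=0$ and $\Xi(\psi v)=\epsilon(Y)$. The integral $\int e^{-\psi}\lambda_x(Y)\,\omega_x^n$ vanishes when $\epsilon=0$, since $v$ has mean zero. Its part linear in $\epsilon$ is
\[
\int_Xe^{-\psi}\big(\epsilon(Y)\,\omega_\cC^n+\psi v\,\cL_\Xi\omega_\cC^n\big)=\int_Xe^{-\psi}\big(\epsilon(Y)-\Xi(\psi v)\big)\,\omega_\cC^n=0 .
\]
So this integral is $O(|x|^4)$ by (\ref{equ first order}). The right side of (\ref{equ moment identity}) is therefore
\[
i\int_Xe^{-\psi}\psi v\rho_x\,\omega_\cC^n+O(|x|^4)=i\,n\mathsf M\int_Lv\rho_x+O(|x|^4).
\]
Comparing the two sides with (\ref{equ m}) finishes the proof.
\end{proof}

\subsection{The model potentials}

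Let $u_x\perp\cH$ be the basic function such that $\Box(\psi u_x)$ is the component of $\rho_x$ orthogonal to $\cH$. Define
\begin{equation}\label{equ model}
\Psi_x=\psi\,\big(1+u_x+2\,m(x)\log r\big).
\end{equation}
Then $\Psi_x=\psi+O(|x|^2)$. By (\ref{equ log}) and Proposition \ref{prop moment}, $\Box(\Psi_x-\psi)=\rho_x+O(|x|^3)$. Hence
\begin{equation}\label{equ model error}
\log\frac{(i\partial_{J_x}\db_{J_x}\Psi_x)^n}{\vol_x}=O(|x|^3).
\end{equation}
In particular the model metric has Ricci curvature $O(|x|^3)$.

On a conical tubular neighbourhood of $X$ define $\pi_x(q+\zeta)=f_x^{-1}(q)$, where $q\in X$ and $\zeta\in\nu_q$. Thus $\pi_x\circ\phi_x=\mathrm{id}$, and $\pi_x$ commutes with dilations. Put $\widehat\Psi_x=\Psi_x\circ\pi_x$. These functions are $K$-equivariant in $x$, and $\widehat\Psi_x-\widehat\Psi_{x'}=O(|x-x'|)$. The next lemma compares the models at two consecutive scales.

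\begin{lem}\label{lem transition}
Let $x\in\cO_*$, let $v\in\widehat\cH$ be small, and put $a=e^{A_v}$. On the graph of a section of $\nu$ which is $O(\eta)$, identified with a part of $X$ by $\pi_x$, we have
\[
e^{-2}\,\widehat\Psi_{ax}\circ a\Lambda-\widehat\Psi_x=2\psi\,(v+m(x))+O\big((|v|+|x|^2)(|v|+|x|+\eta)\big).
\]
\end{lem}
\begin{proof}
Replacing $ax$ by $x$ costs $O(|v||x|)$. By (\ref{equ model}), $e^{-2}\widehat\Psi_x\circ\Lambda=\widehat\Psi_x+2(\psi\,m(x))\circ\pi_x$. Composing the last term with $a$ changes it by $O(|v||x|^2)$. Finally,
\[
\widehat\Psi_x\circ a-\widehat\Psi_x=A_v\widehat\Psi_0+O(|v|^2+|v||x|),
\]
and $A_v\widehat\Psi_0=2\psi v$ on $X$.
\end{proof}

\begin{lem}\label{lem null cone}
There is $c>0$ such that $|m(y)|\geq c|y|^2$ for all $y\in T$ with $0\in\overline{Gy}$.
\end{lem}
\begin{proof}
These $y$ form a closed cone, the common zero set of the non-constant homogeneous invariant polynomials. Suppose $m(y)=0$. Since $A_1$ acts trivially, each convex function $s\mapsto|e^{sA_v}y|^2$, $v\in\widehat\cH$, is then minimal at $s=0$. So $|y|$ is minimal on $Gy$ (cf.\ \cite{KN}), and $y=0$. The bound follows by compactness and homogeneity.
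\end{proof}

\section{Regularity and proof of Theorems \ref{Thm rate} and \ref{Thm flow}}\label{section regularity}

Let $Z$ be a K\"ahler--Einstein germ, normalized as in (\ref{equ orbit}).

\begin{lem}\label{lem close}
There is $c>0$ with the following property. Let $b=ab_j$, with $a$ in a small neighbourhood of $1\in G$, and let $x=bx_*$. Over any compact subset of $X$ and for large $j$, the submanifold $b\Lambda^jZ$ is the graph of a section $\zeta_x+O(e^{-cj})$ of $\nu$.
\end{lem}
\begin{proof}
Take a homogeneous basis $P_i$ of $I_{x_*}$. By Definition \ref{Def germ}(a), there are germs $P_i+Q_i$ vanishing on $Z$, where all terms of $Q_i$ have degree at least $\deg P_i+2c$. Since $b_{j+1}b_j^{-1}\to1$, we have $\|b^{\pm1}\|\leq C_\epsilon e^{\epsilon j}$ for every $\epsilon>0$.

Transform these germs by $b\Lambda^j$ and take linear combinations. For each $P$ in a fixed basis of $I$, we obtain a holomorphic function $P+x(P)+O(e^{-cj})$ on any fixed ball which vanishes on $b\Lambda^jZ$. By Definition \ref{Def germ}(b), $b\Lambda^jZ$ is the graph of a small section. This section solves (\ref{equ graph}) up to $O(e^{-cj})$, and the implicit function theorem gives the claim.
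\end{proof}

We identify $b\Lambda^jZ$ locally with $X$ by $\pi_x$, and define the closed $(1,1)$-form
\[
\gamma_j(b)=e^{2j}\omega-\ddb\widehat\Psi_x\qquad\text{on }b\Lambda^jZ .
\]
For a $2$-form $\gamma$ let $\Pi\gamma\in\widehat\cH$ be the $L^2$ projection of $\gamma(r\partial_r,\xi)|_L$. Then $\Pi\,\ddb(\psi v)=v$ for $v\in\widehat\cH$.

\begin{lem}\label{lem gauge}
After multiplying the $b_j$ by bounded elements of $G$, we can keep Definition \ref{Def germ} and (\ref{equ orbit}), and also have for large $j$
\[
\Pi\gamma_j(b_j)=0,\qquad b_{j+1}=e^{A_{v_j}}b_j,\qquad v_j\in\widehat\cH,\quad v_j\to0 .
\]
\end{lem}
\begin{proof}
As $j\to\infty$, the continuous maps $v\mapsto\Pi\gamma_j(e^{A_v}b_j)$ converge, uniformly near $0$, to
\[
v\mapsto\Pi\big((e^{-A_v})^*\omega_\cC-\omega_\cC\big)=-2v+O(|v|^2).
\]
By degree theory they have zeros tending to $0$. This gives the first condition. That condition is preserved when $b_j$ is multiplied by an element of $K$. So we can remove, inductively, the $K$-factor in the polar decomposition of $b_{j+1}b_j^{-1}$.
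\end{proof}

Write $\gamma_j=\gamma_j(b_j)$, and let $A=\{e^{-2}\leq r\leq e^2\}$. Put
\begin{equation}\label{equ graph norm}
\theta_j=\|\gamma_j\|_{C^0(A)}+|v_j+m(x_j)|,\qquad\epsilon_j=|x_j|^3+e^{-cj}.
\end{equation}
Both tend to $0$. The quantity $\theta_j$ is our non-linear version of the graph norm of \cite{Wang}: the kernel component $b_j$ enters only through its increments. We need a Liouville lemma, which is proved in the Appendix.

\begin{lem}\label{lem Liouville}
There is $\delta>0$ with the following property. Let $\Gamma$ be a closed real $(1,1)$-form on $X$ with harmonic trace and $|\Gamma|\leq C\max(r,r^{-1})^\delta$. Then $\Gamma=\ddb(\psi v)$ for some $v\in\widehat\cH$.
\end{lem}

We decrease $c$ so that $c\leq\delta$.

\begin{prop}\label{prop main}
We have $\gamma_j=O(\epsilon_j)$ and $|v_j+m(x_j)|\leq C\epsilon_j$.
\end{prop}
\begin{proof}
\emph{Step 1: interior estimates.} The two terms of $\gamma_j$ are K\"ahler forms for the same complex structure. Both converge smoothly to $\omega_\cC$. Both have Ricci form $O(\epsilon_j)$, by the Einstein equation, (\ref{equ model error}) and Lemma \ref{lem close}. So the logarithm $F_j$ of the ratio of their volume forms satisfies $\ddb F_j=O(\epsilon_j)$ and $|F_j|\leq C|\gamma_j|$.

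We can write $F_j=\operatorname{tr}_j\gamma_j$, where the coefficients of $\operatorname{tr}_j$ converge smoothly to those of the $\omega_\cC$-trace. By the K\"ahler identities, $\gamma\mapsto(d\gamma,d\operatorname{tr}\gamma)$ has injective symbol on real $(1,1)$-forms. Applying elliptic estimates first to $F_j$ and then to $\gamma_j$, we get for $B'\Subset B\Subset X$
\begin{equation}\label{equ interior}
\|\gamma_j\|_{C^k(B')}\leq C(\|\gamma_j\|_{C^0(B)}+\epsilon_j).
\end{equation}

\emph{Step 2: consecutive scales.} Put $s_j=v_j+m(x_j)$, so that $|v_j|\leq\theta_j+C|x_j|^2$. Apply Lemma \ref{lem transition} with $\eta=|x_j|+e^{-cj}$. In the coordinates of scale $j$,
\begin{equation}\label{equ consecutive}
\gamma_j-e^{-2}(e^{A_{v_j}}\Lambda)^*\gamma_{j+1}=2\,\ddb(\psi s_j)+o(\theta_j)+O(\epsilon_j).
\end{equation}
By (\ref{equ interior}) and (\ref{equ consecutive}), it suffices to prove $\theta_j\leq C\epsilon_j$.

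\emph{Step 3: blow-up.} Either $x_j\equiv0$ or $|x_{j+1}|/|x_j|\to1$. Hence $\epsilon_k\leq e^{\delta|k-j|}\epsilon_j$ for all $j,k\geq j_1$, if $j_1$ is large. Suppose $\theta_j/\epsilon_j$ is unbounded. For $\tau>0$, choose $j=j(\tau)\geq j_1$ maximizing $\theta_j/(\epsilon_j+\tau)$. This is possible because $\theta_j\to0$. As $\tau\to0$ the maximum tends to infinity. So $j\to\infty$, $\epsilon_j/\theta_j\to0$, and
\[
\theta_k\leq e^{\delta|k-j|}\theta_j\qquad\text{for all }k\geq j_1 .
\]
By (\ref{equ consecutive}), for each fixed $k\in\mathbb Z$ the forms $\gamma_{j+k}/\theta_j$ are bounded on every compact subset of $X$. By (\ref{equ interior}), along a subsequence they converge smoothly to forms $\Gamma_k$, and $s_{j+k}/\theta_j\to\bar s_k$. The limits are closed, have pluriharmonic trace, and satisfy
\[
\Pi\Gamma_k=0,\qquad\Gamma_k-e^{-2}\Lambda^*\Gamma_{k+1}=2\,\ddb(\psi\bar s_k),\qquad\|\Gamma_k\|_{C^0(A)}+|\bar s_k|\leq e^{\delta|k|},
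\]
with equality in the last relation when $k=0$.

The pointwise norm of $\ddb(\psi\bar s)$ is invariant under dilation. Summing a geometric series, we get $|\Gamma_k|\leq C_k\max(r,r^{-1})^\delta$. Lemma \ref{lem Liouville} and $\Pi\Gamma_k=0$ now give $\Gamma_k=0$ for all $k$. Then $\bar s_0=0$ as well, a contradiction.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm rate}}]
Fix a smooth function $\chi$ on $[0,1]$ which is $0$ near $0$ and $1$ near $1$. Put $b(t)=e^{\chi(t-j)A_{v_j}}b_j$ for $j\leq t\leq j+1$. For $q\in X$ with $t=t(q)$ large, define $\Phi(q)\in Z$ by
\begin{equation}\label{equ Phi}
\pi_{b(t)x_*}\big(b(t)\,\Phi(q)\big)=q .
\end{equation}
After dilation by $\Lambda^j$, the map $\Phi$ near $S_j$ differs by $O(|v_j|)$ from the identification used to define $\gamma_j$. So it is a diffeomorphism between punctured neighbourhoods. Put $y_j=x_j^\top$. By Proposition \ref{prop main}, Lemma \ref{lem close} and (\ref{equ first order}), in the scale-invariant norms on $S_j$,
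\begin{equation}\label{equ expansion}
\Phi^*g=g_\cC+h(y_j)+O(|x_j|^2+e^{-cj}),\qquad\Phi^*J=J_\cC+O(|x_j|+e^{-cj}).
\end{equation}
If $W\cong\cC$ then $x_j=0$, and we are done.

Otherwise $x_j\neq0$, and $|x_j|\asymp|y_j|$ by Lemma \ref{lem graph}. Since $|x_{j+1}|/|x_j|\to1$, we have $\epsilon_j\leq C|y_j|^3$. So
\begin{equation}\label{equ discrete flow}
y_{j+1}=e^{A_{v_j}}y_j,\qquad v_j=-m(y_j)+O(|y_j|^3).
\end{equation}
By (\ref{equ m}),
\[
|y_{j+1}|^2=|y_j|^2-2n(n+1)|m(y_j)|^2+O(|y_j|^5).
\]
The $y_j$ lie in one $G$-orbit and tend to $0$, so $|m(y_j)|\asymp|y_j|^2$ by Lemma \ref{lem null cone}. Hence $|y_{j+1}|^{-2}-|y_j|^{-2}$ lies between two positive constants for large $j$, and
\begin{equation}\label{equ size}
|y_j|\asymp j^{-1/2}.
\end{equation}
With (\ref{equ expansion}) this gives the upper bound. That (\ref{equ too fast}) is impossible follows from (\ref{equ TT}), (\ref{equ expansion}) and (\ref{equ size}), as we show in the Appendix.
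\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Thm flow}}]
Give $K\backslash G$ the $G$-invariant symmetric metric for which the geodesic $s\mapsto Ke^{sA_v}a$ has speed $|v|$. The function $Ka\mapsto|ay_*|^2/(2n(n+1))$ is geodesically convex. By (\ref{equ m}), equation (\ref{equ KN}) is its downward gradient flow. This flow therefore does not increase distances.

Starting from $b_j$, the flow reaches $(1+O(|y_j|^4))\,e^{-A_{m(y_j)}}b_j$ in unit time. By (\ref{equ discrete flow}) and (\ref{equ size}), this point is within $Cj^{-3/2}$ of $Kb_{j+1}$. Thus
\[
d(Kb_{j+1},Ka(j+1))\leq d(Kb_j,Ka(j))+Cj^{-3/2}.
\]
The errors are summable, so $b_ja(j)^{-1}$ is bounded. Our normalizations changed the original $b_j$ only by bounded factors on the left and by one change of coordinates.
\end{proof}

\section{Applications}\label{section applications}

\subsection{Holomorphic functions: proof of Corollary \ref{Cor growth}}

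Since $|v_j|\leq C/j$, the norms of $b_j^{\pm1}$ and $a(t)^{\pm1}$ grow at most polynomially. As $P$ is homogeneous, this gives the bounds on $N_P$. By homogeneity and Theorem \ref{Thm flow}, for each fixed $R$ the supremum of $|P\circ b_j^{-1}|$ on $W_{x_j}\cap\{\|z\|\leq R\}$ is comparable to $N_P(j)$.

Let $r\asymp e^{-j}$. In the coordinate $z'=b_j\Lambda^jz$, the ball $B_r$ lies between the sets $\{\|z'\|\leq R^{-1}\}$ and $\{\|z'\|\leq R\}$, for a fixed $R$. On these sets
\[
e^{dj}f=P\circ b_j^{-1}+O(e^{-c'j})\qquad\text{for some }c'>0 .
\]
By the maximum principle, the supremum of $|f|$ on each set is attained on its boundary. There $b_j\Lambda^jZ$ is exponentially close to $W_{x_j}$, by Lemma \ref{lem close}. Exponentially small errors are negligible compared with $N_P(j)\geq j^{-C}$, and the corollary follows.\qed

\subsection{Ricci-flat examples: proof of Theorem \ref{Thm existence}}

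We use the right inverse at the indicial weight from \cite[Theorem 3.1]{Wang}, in the following special case. A proof is in the Appendix. Fix $\alpha\in(0,1)$, and measure norms on $S_j$ in the cylindrical metric. Write $U^\parallel(t)$ for the projection of $U(t,\cdot)$ to $\cH$, and $U^\perp=U-U^\parallel$.

\begin{lem}\label{lem inverse}
Let $F$ be a $\xi$-invariant function on $\{t\geq j_0\}$ with $\|F\|_{C^\alpha(S_j)}\leq j^{-3/2}$. There is a $\xi$-invariant solution $U=QF$ of $\Box(\psi U)=F$ with $U^\parallel(j_0)=0$ and
\[
\|U^\perp\|_{C^{2,\alpha}(S_j)}+\|\partial_tU^\parallel\|_{C^{1,\alpha}(S_j)}\leq Cj^{-3/2}.
\]
The constant is independent of $j_0\geq2$. The operator $Q$ is linear. On such $F$, it takes $C^{\alpha/2}_{loc}$ convergence to $C^{2,\alpha/2}_{loc}$ convergence.
\end{lem}

Assume (\ref{equ orbit}) with $x_*\neq0$, the other case being trivial. We will choose $M$ large, and then $j_0$ large depending on $M$. Constants without a subscript are independent of both. We regard $\vol_x$ as a measure on $W_x$.

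Let $\mathcal K$ be the set of pairs $(s,u)$, where $s=(s_j)_{j\geq j_0}$ is a sequence in $\cH$, $u$ is a $\xi$-invariant $C^{2,\alpha}$ function on $\{t\geq j_0\}$, and
\[
|s_j|+\|u\|_{C^{2,\alpha}(S_j)}\leq Mj^{-3/2}.
\]
It is convex, and compact for termwise convergence of $s$ and $C^{2,\alpha/2}_{loc}$ convergence of $u$.

\emph{Step 1: the path in $G$.} Fix $b_{j_0}\in G$ with $|b_{j_0}x_*|^2\leq1/j_0$. Given $s$, define new sequences by
\[
x_j=b_jx_*,\qquad v_j=-m(x_j)+s_j+c_j,\qquad b_{j+1}=e^{A_{v_j}}b_j .
\]
The constants $c_j\in\R$ are chosen below and do not affect $x_j$. By Lemma \ref{lem null cone} there is $\kappa>0$ with
\[
|y_{j+1}|^2\leq|y_j|^2\big(1-\kappa|y_j|^2+CMj^{-3/2}\big),\qquad y_j=x_j^\top .
\]
For large $j_0$, the number $j|y_j|^2$ at most doubles in one step, and it does not increase while it exceeds $2/\kappa$. By induction and Lemma \ref{lem graph}, $|x_j|^2\leq C/j$.

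Put $a=e^{A_{s_j-m(x_j)}}$. The function $\ell=\log(a^*\vol_{ax_j}/\vol_{x_j})$ is basic and pluriharmonic, hence constant. Compare (\ref{equ model error}) for $x_j$ and for $ax_j$, using Lemma \ref{lem transition} and $\Box(\psi s_j)=0$. This gives $|\ell|\leq Cj^{-3/2}$. Take $c_j=-\ell/2n$. Then $\vol=b_j^*\vol_{x_j}$ is a measure on $W$ independent of $j$.

\emph{Step 2: the potential.} Define $\Phi$ by (\ref{equ Phi}) with $Z=W$, and use it to regard functions on $\{t\geq j_0\}$ as functions on $W$. Put $\Psi^j=e^{-2j}\,\widehat\Psi_{x_j}\circ b_j\Lambda^j$. On $S_j$ define
\[
\Psi=\Psi^j+\chi(t-j)(\Psi^{j+1}-\Psi^j)+\psi u,\qquad B_s=2\sum_{j_0\leq i<j}s_i+2\chi(t-j)s_j .
\]
By Lemma \ref{lem transition}, $(\Psi^{j+1}-\Psi^j)/\psi=2s_j+O(j^{-3/2})$ on $S_j$. The complex structure and the model metric there are within $O(j^{-1/2})$ of those of the cone. Using (\ref{equ model error}) and $\Box(\psi s_i)=0$, we obtain
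\begin{equation}\label{equ fixed}
\log\frac{(\ddb\Psi)^n}{\vol}=\Box\big(\psi(B_s+u)\big)+\mathcal E(s,u),\qquad\|\mathcal E\|_{C^\alpha(S_j)}\leq Cj^{-3/2}+C_Mj^{-2}.
\end{equation}

\emph{Step 3: the fixed point.} Let $U=-Q\mathcal E(s,u)$, and put
\[
s'_j=\tfrac12\big(U^\parallel(j+1)-U^\parallel(j)\big),\qquad u'=U-B_{s'} .
\]
Then $B_{s'}=U^\parallel$ at integer times. So Lemma \ref{lem inverse} gives
\[
|s_j'|+\|u'\|_{C^{2,\alpha}(S_j)}\leq(C+C_Mj_0^{-1/2})\,j^{-3/2}.
\]
Choosing $M$ and then $j_0$, we get a continuous map $\mathcal K\to\mathcal K$. It has a fixed point by the Schauder--Tychonoff theorem.

At the fixed point, (\ref{equ fixed}) gives $(\ddb\Psi)^n=\vol$. So $\ddb\Psi$ is a smooth Ricci-flat K\"ahler metric. Its rescalings on $W_{x_j}$ converge to $\omega_\cC$ in $C^\alpha_{loc}$, hence smoothly. The ideals of $W_{x_j}$ have the Hilbert function of $\cC$, and every limit of them contains $I$, so they converge to the ideal of $\cC$. Thus Definition \ref{Def germ} holds.\qed

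\section{Appendix}

\begin{proof}[\textbf{Proof of Lemma \ref{lem Liouville}}]
For small $\delta$, separation of variables shows that the trace of $\Gamma$ is constant. Subtracting a multiple of $\omega_\cC=\ddb\psi$, we can assume it is zero. Then $\Gamma$ is closed and coclosed.

In a frame parallel along rays, the Hodge Laplacian is $-\partial_r^2-(2n-1)r^{-1}\partial_r+r^{-2}\mathcal B$, with $\mathcal B$ self-adjoint and elliptic on $L$. Its indicial roots solve $s(s+2n-2)\in\operatorname{Spec}\mathcal B$. For small $\delta$ the only possible root with $|\operatorname{Re}s|\leq\delta$ is the simple root $0$. Hence $\cL_{r\partial_r}\Gamma=2\Gamma$.

In particular $\Gamma$ is exact. By \textbf{F2}, $\Gamma=\ddb u$ for a real function $u$, which is harmonic. Expand $u=\sum u_s$ in homogeneous harmonic functions of degrees $s$. The function $r\partial_ru-2u=\sum(s-2)u_s$ is pluriharmonic. As $b_1(L)=0$, it is the real part of a holomorphic function, which extends over the vertex and is the sum of its homogeneous parts. So $u_s$ is pluriharmonic for $s\neq2$, and $\Gamma=\ddb u_2$. Now apply \textbf{F1}.
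\end{proof}

\begin{proof}[\textbf{Proof of Lemma \ref{lem inverse}}]
By (\ref{equ box}), we can take
\[
\partial_tU^\parallel(t)=-4\int_t^\infty e^{-(2n+2)(\tau-t)}F^\parallel(\tau)\,d\tau,\qquad U^\parallel(j_0)=0 .
\]
On $\xi$-invariant functions orthogonal to $\cH$, the operator (\ref{equ box}) has no indicial root on the imaginary axis. So on the full cylinder it is invertible in H\"older spaces with weights $e^{\beta t}$, for all small $|\beta|$. Its inverse therefore maps functions supported near $S_k$ to $C^{2,\alpha}(S_j)$ with norm at most $Ce^{-\delta'|j-k|}$, for some $\delta'>0$.

Extend $F^\perp$ across $t=j_0$ by reflection and a cutoff, and apply this inverse. The estimate follows from $\sum_{k\geq j_0-1}e^{-\delta'|j-k|}k^{-3/2}\leq Cj^{-3/2}$. The same bound, with exponent $\alpha/2$, gives the continuity by dominated convergence.
\end{proof}

\begin{proof}[\textbf{Proof that (\ref{equ too fast}) is impossible}]
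Suppose $\Phi'$ satisfies (\ref{equ too fast}). Put $\Theta_j=\Lambda^j\circ\Phi^{-1}\circ\Phi'\circ\Lambda^{-j}$. By (\ref{equ expansion}) and (\ref{equ size}),
\begin{equation}\label{equ compare}
\Theta_j^*\big(g_\cC+h(y_j)\big)=g_\cC+o(j^{-1/2})\qquad\text{in }C^1_{loc}(X).
\end{equation}
Under both $\Phi$ and $\Phi'$, the distance to the singular point is $r(1+O(t^{-1/2}))$. So $r\circ\Theta_j=r+O(j^{-1/2})$ locally uniformly. Hence a subsequence of $\Theta_j$ converges in $C^2_{loc}$ to an isometry of the cone.

On the annulus $A$ write $\Theta_j=\iota_j\circ\exp\Xi_j$, where $\iota_j$ is an isometry of the cone and $\Xi_j\to0$ in $C^2$. We choose $\iota_j$ so that $\Xi_j$ is $L^2(A)$-orthogonal to the Killing fields of $L$. The second derivatives of a vector field $\Xi$ are determined by $\nabla\cL_\Xi g_\cC$ and the curvature applied to $\Xi$. So
\[
\|\Xi\|_{C^2(A)}\leq C\big(\|\cL_\Xi g_\cC\|_{C^1(A)}+\|\Xi\|_{C^0(A)}\big).
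\]
By (\ref{equ compare}), $\|\cL_{\Xi_j}g_\cC\|_{C^1(A)}\leq C(j^{-1/2}+\|\Xi_j\|^2_{C^2(A)})$.

We claim that $\|\Xi_j\|_{C^2(A)}\leq Cj^{-1/2}$. Otherwise a subsequence of $\Xi_j/\|\Xi_j\|_{C^2(A)}$ converges in $C^1$ to a non-zero Killing field on $A$. This field annihilates $r$, so it is a Killing field of $L$. That contradicts the orthogonality.

Put $h_j=\iota_j^*h(y_j)$. Now (\ref{equ compare}) gives $h_j+\cL_{\Xi_j}g_\cC=o(j^{-1/2})$ on $A$. Let $\eta(r)$ be a non-negative cutoff supported inside $A$. By (\ref{equ TT}), $\eta h_j$ is divergence free, so it is $L^2$-orthogonal to $\cL_{\Xi_j}g_\cC$. Pairing with $\eta h_j$, we get $|y_j|=o(j^{-1/2})$. This contradicts (\ref{equ size}).
\end{proof}

\end{document}
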